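\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\dom}{dom}

\newcommand{\Nat}{{\mathbb N}}
\newcommand{\PN}{{\mathcal P}(\Nat)}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\eqI}{=_{\cI}}
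\newcommand{\sd}{\mathbin{\triangle}}

\title{Rigidity of analytic quotients of $\mathcal P(\mathbb N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove Farah's rigidity conjecture for isomorphisms: the Proper
Forcing Axiom implies that every isomorphism between quotients of
$\mathcal P(\mathbb N)$ over analytic ideals has a continuous lifting.
\end{abstract}

\maketitle

\section{Introduction}

An ideal $\cI$ on $\Nat$ containing the finite sets determines a closed
subset of $\Nat^*$, the Stone space of $\PN/\cI$. This paper concerns the
homeomorphisms between two such sets when the ideals are analytic subsets
of the Cantor space $\PN$. A \emph{lifting} of a homomorphism
$\Phi:\PN/\cJ\to\PN/\cI$ is a function $F:\PN\to\PN$ such that
$F(a)/\cI=\Phi(a/\cJ)$ for all $a\subset\Nat$. One calls $\Phi$
\emph{trivial} if it has a lifting of the form $a\mapsto h^{-1}(a)$ with
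$h\in\Nat^\Nat$, and \emph{topologically trivial} if it has a continuous
lifting. For $\cI=\fin$ the two notions agree \cite{veli.def,Farah00}. We
write $\cont(\Phi)$ for the ideal of those $A\subset\Nat$ such that
$F\restriction\mathcal P(A)$ agrees modulo $\cI$ with a continuous
function.

Shelah \cite{shelah.pf} proved it consistent that all automorphisms of
$\PN/\fin$ are trivial. Shelah and Stepr\=ans \cite{ShStpfa} derived this
from PFA, Veli\v ckovi\'c \cite{veli.oca} from OCA and MA, and De Bondt,
Farah and Vignati \cite{DFV} from OCA alone. Following work of Just
\cite{Just}, Farah \cite{Farah00} proved from OCA and MA that a
homomorphism into the quotient over an analytic $P$-ideal has a continuous
lifting on an ideal that is ccc over fin. The case of $\fin$ is the source
of what is known under PFA about copies of $\Nat^*$ in $\Nat^*$. Dow
\cite{Dow} has studied how much of this survives in certain
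$\sigma$-closed extensions of models of PFA. In one of them all
autohomeomorphisms of $\Nat^*$ are trivial, although there is a regular
closed copy of $\Nat^*$ that is not clopen.

Farah conjectured that forcing axioms make every isomorphism between
analytic quotients topologically trivial (see
\cite{Farah00,FarahRC} and the survey \cite{corona}). In \cite{FarahLuzin}
he proved this from PFA for the ideals that are countably determined by
closed approximations. These form a class of $F_{\sigma\delta}$ ideals that
includes the $F_\sigma$ ideals and the analytic $P$-ideals. Farah and
Shelah \cite{FaSh} showed that the conclusion for all Borel ideals is
consistent, in a specially constructed model in which
$\mathfrak d=\aleph_1<\mathfrak c$, so that Martin's Axiom fails. Our main
result is that PFA implies the conclusion for all analytic ideals. On the
way we prove that $\cont(\Phi)$ is non-meager for every homomorphism
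$\Phi$ into an analytic quotient.

The outline of the proof is inherited from
\cite{ShStpfa,step.28,Dow}. One adds a generic set $x$ which is in the
ground model on each member of a large ideal. The ground model then
prescribes many pieces of $F(x)$, and if these cannot be assembled one
tries to make the failure permanent by further forcing. The division into
a local step and a global step follows \cite{Farah00,FaSh}. The obstacle
for a general ideal is that the usual ways of freezing a gap need finite
witnesses of disagreement, which is what closed approximations provide. The
new ingredient, Theorem \ref{dichotomy}, is a freezing theorem that uses
nothing about the ideal except that it is analytic.

\section{Preliminaries}

All ideals contain the finite sets, and we count $\PN$ as an ideal.
Homomorphisms preserve the unit. We write $a\eqI b$ for $a\sd b\in\cI$, and
$\forall^*w$ for ``for comeager many $w$''. Analytic sets have the Baire
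property, and the class of analytic sets is closed under $\forall^*$
\cite[29.22]{Kechris}. Borel and analytic sets and Borel functions are
identified with their codes and are reinterpreted in other models. We use
that $\Pi^1_1$ statements are absolute for transitive models of ZFC without
the power set axiom. By Shoenfield's theorem, an analytic ideal is still an
ideal in every forcing extension. A Cohen real is forced to lie in a given
analytic set if and only if that set is comeager.

The first lemma is well known. Item (1) is the theorem of Jalali-Naini and
Talagrand (see \cite{Talagrand}), (2) follows from the topological zero-one
law, and (3) follows from invariance under finite changes and the
Kuratowski--Ulam theorem.

\begin{lemma}\label{meager}
Let $\cK$ be an ideal.
\begin{enumerate}
\item $\cK$ is non-meager if and only if, for every partition of $\Nat$
into finite intervals, some union of infinitely many of the intervals is in
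$\cK$.
\item If $\cK$ is non-meager and analytic, then $\Nat\in\cK$.
\item If $\cK$ is non-meager, then it is non-meager in every non-empty open
set, and it remains so when a Cohen real is added.
\end{enumerate}
\end{lemma}

The next lemma is also standard (see \cite{veli.def,Farah00}).

\begin{lemma}\label{graph}
Let $\cI$ be an analytic ideal and let $F$ be a lifting of a homomorphism
$\Phi:\PN/\cJ\to\PN/\cI$. The following are equivalent for $A\subset\Nat$.
\begin{enumerate}
\item $A\in\cont(\Phi)$.
\item There are a non-empty Polish space $W$ and a Borel function
$\sigma:\mathcal P(A)\times W\to\PN$ such that
$(\forall a\subset A)(\forall^*w)\ \sigma(a,w)\eqI F(a)$.
\item The set $\{(a,v): a\subset A,\ v\eqI F(a)\}$ is analytic.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (1) implies (2). Given (2), the set in (3) is defined by
$(\forall^*w)\ \sigma(a,w)\eqI v$, and so is analytic. Assume (3), with $A$
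infinite. The Jankov--von Neumann theorem \cite[18.1]{Kechris} gives a
Baire measurable $G$ with $G(a)\eqI F(a)$ for all $a\subset A$. The
restriction of $G$ to some comeager set $H$ is continuous. There are a
partition $A=A_0\cup A_1$ and sets $c_i\subset A_i$ such that $H$ contains
every $a\subset A$ for which $a\cap A_0=c_0$ or $a\cap A_1=c_1$. Then
\[
a\mapsto\bigcup_{i<2}\Bigl(G\bigl((a\cap A_i)\cup c_{1-i}\bigr)\cap
F(A_i)\Bigr)
\]
is continuous and agrees with $F$ modulo $\cI$.
\end{proof}

We will use the following form of Silver forcing, a relative of the poset
$\bP_1$ of \cite{Dow}.

\begin{definition}
Let $E$ be a partition of $\Nat$ into finite intervals. An \emph{$E$-set}
is a union of members of $E$. The poset $\bS_E$ consists of the
$\{0,1\}$-valued functions whose domain is a co-infinite $E$-set, ordered
by extension. For $s\in\bS_E$, let $[s]$ be the closed set of those
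$x\subset\Nat$ whose characteristic function extends $s$. The generic
subset of $\Nat$ has the name $\dot x$.
\end{definition}

By the usual fusion argument, $\bS_E$ is proper and each real of the
extension is the value at the generic set of a continuous function from the
ground model. Using universal sets, it follows that each Borel set, and each
Borel function, of the extension is the section at the generic set of one
from the ground model. The latter holds for Cohen forcing as well.

\begin{lemma}\label{cube}
Let $s\in\bS_E$, let $C$ be an infinite $E$-set disjoint from $\dom(s)$,
and let $R\subset[s]$ be co-analytic and non-meager in $[s]$. Then there is
$s'\leq s$ such that $\Nat\setminus\dom(s')\subset C$ and $s'$ forces that
$\dot x\in R$.
\end{lemma}

\begin{proof}
There are a non-empty open $U\subset[s]$ and dense open sets
$U_j\subset[s]$ with $U\cap\bigcap_jU_j\subset R$. We define $s'$ on longer
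and longer initial segments of $\Nat$, leaving out intervals
$J_0,J_1,\ldots\subset C$ from $E$. First make a finite extension that
guarantees membership in $U$. When $J_0,\ldots,J_{j-1}$ have been left out,
run through the finitely many ways of filling them in, and make a finite
extension that guarantees membership in $U_j$ for each of these ways. Then
choose $J_j$ beyond this extension. In the end $[s']\subset R$. This is a
$\Pi^1_1$ statement, so it holds in the forcing extension too.
\end{proof}

We can now state our two theorems.

\begin{theorem}[PFA]\label{localthm}
If $\cI$ is an analytic ideal, $\cJ$ is any ideal, and
$\Phi:\PN/\cJ\to\PN/\cI$ is a homomorphism, then $\cont(\Phi)$ is
non-meager.
\end{theorem}

\begin{theorem}[PFA]\label{mainthm}
If $\cI$ and $\cJ$ are analytic ideals, then every isomorphism from
$\PN/\cJ$ onto $\PN/\cI$ has a continuous lifting.
\end{theorem}

They are proved in Sections \ref{localsec} and \ref{globalsec}
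respectively. Section \ref{auxsec} does not use PFA.

\section{The auxiliary posets $\bQ(\Xi)$ and $\bR(\Xi)$}\label{auxsec}

Throughout this section $\cI$ is an analytic ideal, $Z$ is the compact
space $\PN\times\PN$, and $\Xi$ is a non-empty subset of $Z$. No
definability is assumed of $\Xi$. We think of $(u,v)\in\Xi$ as the equation
$y\cap u\eqI v$ in the unknown $y$.

\begin{definition}
A set $y\subset\Nat$ is a \emph{solution} of $\Xi$ if $y\cap u\eqI v$ for
all $(u,v)\in\Xi$. A \emph{Cohen solution} of $\Xi$ is a Borel function
$\tau:2^\Nat\to\PN$ such that
\[
(\forall (u,v)\in\Xi)\ (\forall^*t)\quad \tau(t)\cap u\eqI v .
\]
The family $\Xi$ is \emph{balanced} if there is no Borel set $B\subset\PN$
such that $u\in B$ and $\Nat\setminus u\notin B$ for all $(u,v)\in\Xi$.
Points $(u,v)$ and $(u',v')$ of $Z$ are \emph{compatible} if
$u\cap v'\eqI u'\cap v$.
\end{definition}

Compatibility is an analytic relation, and two points with a common
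solution are compatible. The following object will take the place of a
frozen gap.

\begin{definition}\label{seal}
A \emph{seal} for $\Xi$ consists of
\begin{itemize}
\item a poset $Q$, written as the union of a continuous increasing sequence
$\langle Q_\delta:\delta<\omega_1\rangle$ of countable sets,
\item non-empty sets $X(p,\delta)\subset\Xi$, for $p\in Q$ and
$\delta<\omega_1$, such that $X(p',\delta')\subset X(p,\delta)$ whenever
$p'\leq p$ and $\delta'\geq\delta$,
\item for each $\delta<\omega_1$, elements $p_\delta\in Q_\delta$ and
$\xi_\delta\in\Xi$, and sets $O_{\delta,n}\subset Q_\delta$ for
$n\in\omega$,
\end{itemize}
subject to these two requirements.
\begin{enumerate}
\item If $p_\delta\geq q_0\geq q_1\geq\cdots$ and $q_n\in O_{\delta,n}$ for
all $n$, then no point of $\bigcap_n\overline{X(q_n,\delta)}$ is compatible
with $\xi_\delta$.
\item For each $\xi\in\Xi$ and $n\in\omega$, the following holds for all
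but finitely many $\delta$: if $p\in Q_\delta$ and $\xi\in X(p,\delta)$,
then there is $q\leq p$ in $O_{\delta,n}$ with $\xi\in X(q,\delta)$.
\end{enumerate}
\end{definition}

For fixed $\delta$, requirement (1) is a $\Pi^1_1$ statement about a
countable poset and countably many closed sets. Everything else in the
definition is plainly upward absolute. So a seal in a transitive model is
still a seal in any larger model with the same $\omega_1$.

\begin{lemma}\label{nosolution}
If there is a seal for $\Xi$, then $\Xi$ has no solution.
\end{lemma}

\begin{proof}
Suppose that $y$ is a solution. The set $L=\{(u,v)\in Z: y\cap u\eqI v\}$
is analytic, it contains $\Xi$, and its points are pairwise compatible. Fix
a continuous surjection $\pi:\omega^\omega\to L$ and, for each $\xi\in\Xi$,
a point $w_\xi$ with $\pi(w_\xi)=\xi$. For $s\in\omega^{<\omega}$ put
\[
X(p,\delta,s)=\{\xi\in X(p,\delta): s\subset w_\xi\}.
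\]
Say that $(p,s)$ is \emph{alive} if $X(p,\delta,s)\neq\emptyset$ for all
$\delta<\omega_1$. Each $(p,\emptyset)$ is alive. Since the sets decrease
with $\delta$, if $(p,s)$ is alive then so is $(p,s^\frown j)$ for some
$j$.

Let $(p,s)$ be alive and let $n\in\omega$. Call $\delta$
\emph{exceptional} for $(p,s,n)$ if $p\in Q_\delta$ and there is no
$q\leq p$ in $O_{\delta,n}$ with $X(q,\delta,s)\neq\emptyset$. Only
finitely many $\delta$ are exceptional. Otherwise there would be infinitely
many below some $\gamma<\omega_1$, and any $\xi\in X(p,\gamma,s)$ would
violate (2).

For each $p\in Q$ choose $\gamma(p)<\omega_1$ such that
$X(p,\gamma(p),s)=\emptyset$ whenever $(p,s)$ is not alive, and such that
$\gamma(p)$ is above all the ordinals exceptional for any $(p,s,n)$ with
$(p,s)$ alive. By continuity there is a $\delta$ with $\gamma(p)<\delta$
for all $p\in Q_\delta$. Then for every $p\in Q_\delta$, every $s$ with
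$(p,s)$ alive, and every $n$, there is $q\leq p$ in $O_{\delta,n}$ such
that $(q,s)$ is alive.

We can therefore choose $p_\delta\geq q_0\geq q_1\geq\cdots$ and
$w\in\omega^\omega$ so that $q_n\in O_{\delta,n}$ and
$(q_n,w\restriction n)$ is alive for every $n$. Pick
$\eta_n\in X(q_n,\delta,w\restriction n)$. These points converge to
$\pi(w)$, so $\pi(w)\in\bigcap_n\overline{X(q_n,\delta)}$. Both $\pi(w)$
and $\xi_\delta$ are in $L$, so they are compatible. This contradicts (1).
\end{proof}

From here until Theorem \ref{dichotomy} we assume CH. By a
\emph{$\sigma$-filter} on a Polish space we mean a proper filter in its
algebra of Borel sets that is closed under countable intersections.

\begin{definition}
The poset $\bQ=\bQ(\Xi)$ consists of the $\sigma$-filters on $Z$ that
contain every Borel superset of $\Xi$. We put $\cF'\leq\cF$ if
$\cF'\supset\cF$.
\end{definition}

Every member of a filter in $\bQ$ meets $\Xi$. Let
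$\theta=(2^{\aleph_1})^+$ and fix a well-ordering $\lhd$ of $H(\theta)$.
Note that $\bQ$ and all subsets of $H(\omega_2)$ are elements of
$H(\theta)$. Let $\cC$ be the set of countable elementary submodels of
$(H(\theta),\in,\lhd)$ that have $\Xi$ and a code for $\cI$ as elements.

For $M\in\cC$ we consider forcing over $V$ with the countable poset
$\bQ\cap M$. Given a clopen subset of $Z$, the filters containing either it
or its complement are dense. So there is a unique point of $Z$ that lies in
every clopen set belonging to a member of the generic filter. Let $\dot g$
name this point. We say that $M$ is \emph{good} if $\bQ\cap M$ forces that
$\dot g$ is compatible with every member of $\Xi$, whether or not that
member is in $M$.

\begin{lemma}\label{mirror}
If $\Xi$ is balanced and some $M\in\cC$ is good, then $\Xi$ has a Cohen
solution.
\end{lemma}

\begin{proof}
For $\cF\in\bQ$, let $\rho(\cF)$ be the $\sigma$-filter of Borel sets
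$B\subset\PN$ with $B\times\PN\in\cF$. We first observe:
\begin{equation}\label{lift}
\begin{gathered}
\text{if $\cG\supset\rho(\cF)$ is a $\sigma$-filter on $\PN$,}\\
\text{then there is $\cF'\leq\cF$ with $\rho(\cF')=\cG$.}
\end{gathered}
\end{equation}
Indeed, let $\cF'$ be generated by $\cF$ and the sets $B'\times\PN$ with
$B'\in\cG$. Suppose that $C\cap(B'\times\PN)\subset B\times\PN$, where
$C\in\cF$, $B'\in\cG$, and $B$ is Borel. Then
$B\cup(\PN\setminus B')\in\rho(\cF)\subset\cG$, and so $B\in\cG$. This
shows both that $\cF'$ is proper and that $\rho(\cF')=\cG$.

For $B\subset\PN$ let $B^\dagger=\{\Nat\setminus u:u\in B\}$, and for a
filter $\cG$ let $\cG^\dagger=\{B^\dagger:B\in\cG\}$. Let $\bQ^{(2)}$ be the
set of pairs $(\cF_0,\cF_1)$ from $\bQ\cap M$ such that
$\rho(\cF_1)=\rho(\cF_0)^\dagger$, ordered coordinatewise.

This poset is not empty. If $\mathbf 1$ is the largest element of $\bQ$,
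then $\rho(\mathbf 1)$ consists of the Borel sets containing all first
coordinates of members of $\Xi$. Because $\Xi$ is balanced, every member of
$\rho(\mathbf 1)$ meets every member of $\rho(\mathbf 1)^\dagger$. Together
they generate a $\sigma$-filter $\cG\in M$ with $\cG^\dagger=\cG$. By
\eqref{lift} there is $\cF\in\bQ\cap M$ with $\rho(\cF)=\cG$, and then
$(\cF,\cF)\in\bQ^{(2)}$.

Also by \eqref{lift}, applied in $M$, any extension of one coordinate of a
condition in $\bQ^{(2)}$ can be matched by an extension of the other. Hence
each coordinate of a $V$-generic filter on $\bQ^{(2)}$ generates a
$V$-generic filter on $\bQ\cap M$. Let $(u_0,v_0)$ and $(u_1,v_1)$ be the
two values of $\dot g$. The definition of $\bQ^{(2)}$ ensures that
$u_1=\Nat\setminus u_0$. Since $M$ is good, each $(u,v)\in\Xi$ satisfies
\[
u\cap(v_0\cup v_1)\eqI(u_0\cap v)\cup(u_1\cap v)=v .
\]
Thus the countable poset $\bQ^{(2)}$ adds a solution of $\Xi$. Therefore
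Cohen forcing adds one, and a Borel function representing its name is a
Cohen solution.
\end{proof}

Now suppose that no member of $\cC$ is good. For each $N\in\cC$ there are
$\cF^N\in\bQ\cap N$, $\xi^N\in\Xi$, and a decreasing sequence
$\langle O^N_n:n\in\omega\rangle$ of dense open subsets of $\bQ\cap N$ with
this property:
\begin{itemize}
\item[$(*)$] if $\cF^N\geq\cF_0\geq\cF_1\geq\cdots$ and $\cF_n\in O^N_n$
for all $n$, then no point lying in all the clopen members of
$\bigcup_n\cF_n$ is compatible with $\xi^N$.
\end{itemize}
To see this, let $\cF^N$ force that $\dot g$ is not compatible with
$\xi^N$. Take a countable elementary submodel of a large $H(\chi)$ that has
$N$ and $\xi^N$ as elements, and let $O^N_n$ be the intersection of the
first $n$ dense open subsets of $\bQ\cap N$ in that model. A sequence as in
$(*)$ generates a filter generic over the model, so $(*)$ follows from
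$\Pi^1_1$ absoluteness.

We always use the $\lhd$-least triple
$(\cF^N,\xi^N,\langle O^N_n\rangle_n)$ with these properties. Define
\[
Y_n(N)=\Xi\setminus\bigcup\Bigl\{\,\bigcap(\cF\cap N):\cF\in O^N_n\Bigr\}.
\]
The sets $Y_n(N)$ increase with $n$, and $Y_n(N)\in N'$ whenever
$N\in N'\in\cC$. They are relatively Borel in $\Xi$, so by CH there are at
most $\aleph_1$ different ones. Moreover
\begin{equation}\label{inside}
Y_n(N)\cap N=\emptyset ,
\end{equation}
because for $\xi\in\Xi\cap N$ the filter of all Borel sets containing $\xi$
is a minimal element of $\bQ\cap N$, and hence is in $O^N_n$.

The \emph{$n$-trace} of $N\in\cC$ is the pair $(N\cap H(\omega_2),Y_n(N))$,
which is an element of $H(\omega_2)$. A set of $n$-traces is
\emph{cofinal} if the first coordinates of its members cover $H(\omega_2)$.

\begin{lemma}\label{pierce}
Let $M\in\cC$, let $\cX\in M$ be a cofinal set of $n$-traces, and let
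$S\subset\Xi$ be finite. Then there is $(P,Y)\in\cX\cap M$ with
$Y\cap S=\emptyset$.
\end{lemma}

\begin{proof}
Suppose not. Let $k=|S|$ and let $\mathcal Y\in M$ be the set of second
coordinates of members of $\cX$. The set $S$ meets every member of
$\mathcal Y\cap M$. By elementarity, for every countable subfamily of
$\mathcal Y$ there is a $k$-element subset of $\Xi$ meeting all its
members. As $|\mathcal Y|\leq\aleph_1$, there is a sequence
$\langle\xi^\gamma_i:\gamma<\omega_1,\ i<k\rangle$ in $\Xi$ such that each
$Y\in\mathcal Y$ meets $\{\xi^\gamma_i:i<k\}$ for all but countably many
$\gamma$. This sequence is in $H(\omega_2)$, so it belongs to some
$N\in\cC$ whose $n$-trace is in $\cX$.

We choose uncountable sets
$\omega_1=\Gamma_0\supset\Gamma_1\supset\cdots\supset\Gamma_k$ in $N$ and
filters $\cF_i\in O^N_n$. Given $\Gamma_i$, let $\cG_i$ consist of the Borel
sets that contain $\xi^\gamma_i$ for all but countably many
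$\gamma\in\Gamma_i$. Then $\cG_i\in\bQ\cap N$, so there is
$\cF_i\leq\cG_i$ in $O^N_n$. Each member of $\cF_i$ contains $\xi^\gamma_i$
for uncountably many $\gamma\in\Gamma_i$, since otherwise its complement
would be in $\cG_i$. The filter $\cF_i$ has size at most $\aleph_1$ and is
closed under countable intersections. Diagonalizing, we get an uncountable
$\Gamma_{i+1}\subset\Gamma_i$ such that each member of $\cF_i$ contains
$\xi^\gamma_i$ for all but countably many $\gamma\in\Gamma_{i+1}$. By
elementarity we can take $\Gamma_{i+1}\in N$.

For all but countably many $\gamma\in\Gamma_k$ we now have
$\xi^\gamma_i\in\bigcap(\cF_i\cap N)$ for every $i<k$. For these $\gamma$
the set $\{\xi^\gamma_i:i<k\}$ misses $Y_n(N)$. This is a contradiction,
because $Y_n(N)\in\mathcal Y$.
\end{proof}

The second poset adds a continuous chain of models along which, for each
$n$, the sets $Y_n(N)$ are point-finite. Its form comes from Baumgartner's
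poset for adding a club with finite conditions \cite{Baum} and
Todorcevic's method of side conditions \cite{Todor}. The function $d$ is a
decoration in the sense of Neeman \cite{Neeman}.

\begin{definition}
The poset $\bR=\bR(\Xi)$ consists of the triples $p=(\cN_p,d_p,W_p)$ where
\begin{enumerate}
\item $\cN_p$ is a finite $\in$-chain of members of $\cC$,
\item $d_p$ assigns a finite subset of $H(\theta)$ to each $N\in\cN_p$, and
$d_p(N)\in N'$ whenever $N\in N'$ are both in $\cN_p$,
\item $W_p$ is a finite subset of $\Xi\times\omega$.
\end{enumerate}
We put $q\leq p$ if $\cN_q\supset\cN_p$, $W_q\supset W_p$,
$d_q(N)\supset d_p(N)$ for $N\in\cN_p$, and $\xi\notin Y_n(N)$ whenever
$(\xi,n)\in W_p$ and $N\in\cN_q\setminus\cN_p$.
\end{definition}

If $p\in M\in\cC$, then by \eqref{inside} we obtain an extension $p+M$ of
$p$ by adding $M$ to $\cN_p$ with $d(M)=\emptyset$.

\begin{lemma}\label{proper}
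The poset $\bR$ is proper.
\end{lemma}

\begin{proof}
Let $M^*$ be a countable elementary submodel of a large $H(\chi)$
containing all the objects defined above, and let $p\in\bR\cap M^*$. Then
$M=M^*\cap H(\theta)$ is in $\cC$. We show that $p+M$ is
$(M^*,\bR)$-generic. Let $D\in M^*$ be dense and open, and let $r\leq p+M$
be in $D$. We must find a member of $D\cap M^*$ that is compatible with
$r$.

Let $r_0=(\cN_r\cap M,\ d_r\restriction M,\ W_r\cap M)$. This is a
condition in $M$, and $r\leq r_0$ by \eqref{inside}. List
$\cN_r\setminus M$ as $M=M_0\in M_1\in\cdots\in M_{k-1}$. Choose a finite
$S\subset\Xi$ and an integer $n$ with $W_r\subset S\times n$, and let $e_i$
be the $n$-trace of $M_i$.

Let $\cT_k$ be the set of $k$-tuples that list the $n$-traces of the
members of $\cN_{r'}\setminus\cN_{r_0}$, in increasing order, for some
$r'\in D$ with $r'\leq r_0$ and $|\cN_{r'}\setminus\cN_{r_0}|=k$. This is a
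subset of $H(\omega_2)$ that belongs to $M^*$, so it belongs to $M$. By
downward recursion on $i<k$, let $\cT_i$ be the set of $i$-tuples $t$ for
which
\[
\cX(t)=\{e: t^\frown e\in\cT_{i+1}\}
\]
is cofinal. Each $\cT_i$ is in $M$.

We claim that $(e_0,\ldots,e_{i-1})\in\cT_i$ for all $i\leq k$. For $i=k$
this is witnessed by $r$. Suppose that it holds for $i+1$. The set
$\cX(e_0,\ldots,e_{i-1})$ is an element of $M_i$ and has $e_i$ as a member.
If it were not cofinal, then some element of $M_i\cap H(\omega_2)$ would
lie outside all its first coordinates. That is impossible, since
$M_i\cap H(\omega_2)$ is the first coordinate of $e_i$.

So the empty tuple is in $\cT_0$. Applying Lemma \ref{pierce} $k$ times, we
find a tuple in $\cT_k\cap M$ all of whose entries have second coordinate
disjoint from $S$. By elementarity it has a witness $r'\in D\cap M^*$. Thus
$r'\in M$, $r'\leq r_0$, and $Y_n(N)\cap S=\emptyset$ for every
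$N\in\cN_{r'}\setminus\cN_{r_0}$.

Define $q$ by $\cN_q=\cN_{r'}\cup\{M_0,\ldots,M_{k-1}\}$ and
$W_q=W_{r'}\cup W_r$, with $d_q$ agreeing with $d_{r'}$ on $\cN_{r'}$ and
with $d_r$ on the $M_i$. Since $r'\in M_0$, this is a condition, and
$q\leq r'$ by \eqref{inside}. The choice of $r'$ gives $q\leq r$.
\end{proof}

\begin{lemma}\label{addseal}
The poset $\bR$ forces that there is a seal for $\Xi$.
\end{lemma}

\begin{proof}
Let $G$ be generic and let $\cN=\bigcup_{p\in G}\cN_p$. The extensions
$p+M$ show that $\cN$ covers $H(\theta)^V$. It is an $\in$-chain of
countable models and $\omega_1$ is preserved, so it has an increasing
enumeration $\langle N_\delta:\delta<\omega_1\rangle$.

This enumeration is continuous. Let $\delta$ be a limit ordinal and let
$a\in N_\delta$. Any condition whose chain includes $N_0$ and $N_\delta$
can be extended by adding $a$ to $d(N)$, where $N$ is the predecessor of
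$N_\delta$ in that chain. Hence $a\in d_p(N_\gamma)$ for some $p\in G$ and
$\gamma<\delta$, and so $a\in N_{\gamma+1}$.

Put $Q=\bQ^V$, $Q_\delta=Q\cap N_\delta$, and
\[
X(\cF,\delta)=\Xi\cap\bigcap(\cF\cap N_\delta).
\]
This set is not empty, since $\bigcap(\cF\cap N_\delta)\in\cF$, and it is
monotone in $\cF$ and $\delta$ as required. Let
$p_\delta=\cF^{N_\delta}$, $\xi_\delta=\xi^{N_\delta}$, and
$O_{\delta,n}=O^{N_\delta}_n$. The closure of $X(\cF,\delta)$ is contained
in every clopen member of $\cF$. So requirement (1) of Definition
\ref{seal} follows from $(*)$, which remains true in $V[G]$ by
absoluteness.

For requirement (2), fix $\xi\in\Xi$ and $n$. Some $p\in G$ has
$(\xi,n)\in W_p$. If $N_\delta$ is not in the finite set $\cN_p$, then
$\xi\notin Y_n(N_\delta)$, so there is $\cF'\in O_{\delta,n}$ with
$\xi\in X(\cF',\delta)$. Suppose that $\cF\in Q_\delta$ and
$\xi\in X(\cF,\delta)$, and let $\cF''\in N_\delta$ be the family of Borel
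sets that contain $B\cap B'$ for some $B\in\cF$ and $B'\in\cF'$. By
elementarity, every member of $\cF''\cap N_\delta$ contains such an
intersection with $B,B'\in N_\delta$, and so has $\xi$ as an element. In
particular $\emptyset\notin\cF''$. Thus $\cF''$ is a common extension of
$\cF$ and $\cF'$ in $Q_\delta$, it lies in the open set $O_{\delta,n}$, and
$\xi\in X(\cF'',\delta)$.
\end{proof}

We summarize the section in a theorem of ZFC.

\begin{theorem}\label{dichotomy}
If $\Xi$ is balanced, then either $\Xi$ has a Cohen solution or some proper
poset forces that there is a seal for $\Xi$.
\end{theorem}

\begin{proof}
Suppose that there is no Cohen solution, and force CH with countable
conditions. No reals are added, so $\Xi$ is still balanced and still has no
Cohen solution. By Lemma \ref{mirror}, no member of $\cC$ is good. Now
force with $\bR(\Xi)$ and apply Lemmas \ref{proper} and \ref{addseal}.
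\end{proof}

The hypothesis cannot be dropped, even for $\cI=\fin$. Identify $\Nat$ with
$\Nat\times\Nat$, and let $\Xi$ consist of the pairs $(u,u)$ where $u$ is a
column and the pairs $(u,\emptyset)$ where $u$ meets each column in a
finite set. An extension contains a solution of $\Xi$ exactly when it
contains a dominating real. So there is no Cohen solution, and no proper
poset adds a seal.

\section{Continuous liftings on a non-meager ideal}\label{localsec}

We now assume PFA. Fix an analytic ideal $\cI$, a homomorphism
$\Phi:\PN/\cJ\to\PN/\cI$, and a lifting $F$ of $\Phi$. We may choose $F$ so
that $F(\Nat\setminus a)=\Nat\setminus F(a)$ for all $a$.

\begin{definition}
A \emph{fragment} of $F$ is a triple $(R,u,\Theta)$ such that $R\subset\PN$
is closed, $u\subset\Nat$, $\Theta:R\to\PN$ is continuous, and
$F(z)\cap u\eqI\Theta(z)$ for all $z\in R$. For a set $x\subset\Nat$ in a
forcing extension, let
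\[
\Xi(x)=\{(u,\Theta(x)) : (R,u,\Theta)\in V\text{ is a fragment of $F$ and }
x\in R\}.
\]
\end{definition}

The next lemma is our only application of PFA. We use the axiom in the
following standard form (see the proof of \cite[Theorem 2.53]{Woodin}). If
$\bP$ is proper and $\chi$ is a large regular cardinal, then there are
$K\prec H(\chi)$, containing $\omega_1\cup\{\bP\}$ and any prescribed
parameter, and a filter on $\bP\cap K$ that meets every dense subset of
$\bP$ belonging to $K$.

\begin{lemma}[PFA]\label{pfa}
Let $\bP$ be proper and let $\dot x$ be a $\bP$-name for a subset of
$\Nat$. If $\bP$ forces that $\Xi(\dot x)$ is balanced, then it forces that
$\Xi(\dot x)$ has a Cohen solution.
\end{lemma}

\begin{proof}
Otherwise, after passing below a condition, Theorem \ref{dichotomy} gives a
proper two-step iteration $\bP'$ beginning with $\bP$ that forces that there
is a seal for $\Xi(\dot x)$. Take $K$ and a filter as above for $\bP'$,
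with $\dot x$, a code for $\cI$, and the set of codes of fragments in $K$.
Let $\bar K$ be the transitive collapse of $K$ and let $G$ be the image of
the filter. Then $\bar K[G]$ is a transitive set in $V$ that computes
$\omega_1$ correctly. It contains a set $x\subset\Nat$ and a seal for the
family
\[
\Xi'=\{(u,\Theta(x)) : (R,u,\Theta)\in K\text{ is a fragment of $F$ and }
x\in R\}.
\]
By the remark after Definition \ref{seal}, this is a seal in $V$. But $x$
is in the domain of $F$, and by the definition of a fragment $F(x)$ is a
solution of $\Xi'$. This contradicts Lemma \ref{nosolution}.
\end{proof}

Fix a partition $E$ of $\Nat$ into finite intervals. If $s\in\bS_E$ and
$A\subset\dom(s)$, then the closed set $[s]$, the set $F(A)$, and the
constant function with value $F(A\cap s^{-1}(1))$ form a fragment. Hence
\begin{equation}\label{known}
s\Vdash\bigl(F(A),F(A\cap s^{-1}(1))\bigr)\in\Xi(\dot x).
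\end{equation}

\begin{lemma}\label{silverbalanced}
The poset $\bS_E$ forces that $\Xi(\dot x)$ is balanced.
\end{lemma}

\begin{proof}
Otherwise there are $s\in\bS_E$ and a Borel set $B\subset\PN\times\PN$ such
that $s$ forces that $(\dot x,u)\in B$ and
$(\dot x,\Nat\setminus u)\notin B$ for all $(u,v)\in\Xi(\dot x)$. Split
$\Nat\setminus\dom(s)$ into infinite $E$-sets $A$ and $C$, and let
\[
R=\{x\in[s]:(x,F(A))\in B\}.
\]
Suppose that $R$ is non-meager in $[s]$. By Lemma \ref{cube}, some
$s'\leq s$ with $\Nat\setminus A\subset\dom(s')$ forces that
$(\dot x,F(A))\in B$. By \eqref{known}, $s'$ forces that
$F(\Nat\setminus A)$ is the first coordinate of a member of $\Xi(\dot x)$.
The complement of this set is $F(A)$, so $s'$ also forces that
$(\dot x,F(A))\notin B$.

So $[s]\setminus R$ is non-meager in $[s]$. Now some $s'\leq s$ with
$\Nat\setminus\dom(s')\subset C$ forces that $(\dot x,F(A))\notin B$. Since
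$A\subset\dom(s')$, this too contradicts \eqref{known} and the choice of
$B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localthm}]
By Lemma \ref{meager}(1), it suffices to find an infinite $E$-set in
$\cont(\Phi)$. By Lemmas \ref{pfa} and \ref{silverbalanced}, there are
$s\in\bS_E$ and a Borel function $\tau:\PN\times2^\Nat\to\PN$ such that $s$
forces that $\tau(\dot x,\cdot)$ is a Cohen solution of $\Xi(\dot x)$.
Split $\Nat\setminus\dom(s)$ into infinite $E$-sets $A$ and $C$. We show
that $A\in\cont(\Phi)$.

For $a\subset A$, let $s_a$ be the extension of $s$ to $\dom(s)\cup A$ that
takes the value $1$ on $a$ and $0$ on $A\setminus a$. By \eqref{known},
$s_a$ forces that $\dot x$ is in the analytic set
\[
R_a=\{x\in[s_a] : (\forall^*t)\ \tau(x,t)\cap F(A)\eqI F(a)\}.
\]
By Lemma \ref{cube}, $R_a$ must be comeager in $[s_a]$. For $a\subset A$,
$c\subset C$ and $t\in2^\Nat$, put
\[
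\sigma(a,c,t)=\tau\bigl(s^{-1}(1)\cup a\cup c,\ t\bigr)\cap F(A).
\]
This is a Borel function. By the Kuratowski--Ulam theorem, for each
$a\subset A$ we have $\sigma(a,c,t)\eqI F(a)$ for comeager many
$(c,t)\in\mathcal P(C)\times2^\Nat$. Lemma \ref{graph} completes the proof.
\end{proof}

\section{All isomorphisms have continuous liftings}\label{globalsec}

We keep $\cI$, $\Phi$ and $F$ as in the previous section. Let $\cK(\Phi)$
be the set of all $u\subset\Nat$ for which there is a fragment of the form
$(\PN,u,\Theta)$. It is an ideal. It differs from $\cont(\Phi)$ in that it
lives on the side of the range of $\Phi$.

\begin{lemma}[PFA]\label{global}
If $\cK(\Phi)$ is non-meager, then $\Phi$ has a continuous lifting.
\end{lemma}

\begin{proof}
Let $\dot x$ be the name for a Cohen generic subset of $\Nat$. Each member
of the ground model ideal $\cK(\Phi)$ is the first coordinate of a member
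of $\Xi(\dot x)$. By Lemma \ref{meager}(3), every Borel set of the
extension that contains $\cK(\Phi)$ is comeager, and so is every Borel set
that contains the complements of the members of $\cK(\Phi)$. Two such sets
cannot be disjoint, so $\Xi(\dot x)$ is forced to be balanced.

By Lemma \ref{pfa}, there is a Borel function
$\tau:\PN\times2^\Nat\to\PN$ such that $\tau(\dot x,\cdot)$ is forced to be
a Cohen solution of $\Xi(\dot x)$. If $(\PN,u,\Theta)$ is a fragment, it
follows that $\tau(x,t)\cap u\eqI\Theta(x)$ for comeager many $(x,t)$.
Therefore, in $V$,
\begin{equation}\label{generic}
(\forall u\in\cK(\Phi))\ (\forall^*(x,t))\quad
\tau(x,t)\cap u\eqI F(x)\cap u .
\end{equation}

Define the Borel function $\sigma(a,x,t)=\tau(x,t)\sd\tau(x\sd a,t)$, and
fix $a\subset\Nat$. The family
\[
\mathcal L=\bigl\{u\subset\Nat : (\forall^*(x,t))\
\sigma(a,x,t)\cap u\eqI F(a)\cap u\bigr\}
\]
is an analytic ideal. The map $(x,t)\mapsto(x\sd a,t)$ is a homeomorphism,
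and $F(x)\sd F(x\sd a)\eqI F(a)$ for every $x$. So \eqref{generic} shows
that $\cK(\Phi)\subset\mathcal L$. By Lemma \ref{meager}(2),
$\Nat\in\mathcal L$. We have shown that for every $a$,
$\sigma(a,x,t)\eqI F(a)$ for comeager many $(x,t)$. By Lemma \ref{graph},
$\Nat\in\cont(\Phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\Phi$ be an isomorphism and let $\cJ$ be analytic. Theorem
\ref{localthm} applies to $\Phi^{-1}$, so $\cont(\Phi^{-1})$ is non-meager.
By Lemma \ref{global} it suffices to show that
$\cont(\Phi^{-1})\subset\cK(\Phi)$.

Let $u\in\cont(\Phi^{-1})$, let $\Psi:\mathcal P(u)\to\PN$ be a continuous
function that witnesses this, and put $A=\Psi(u)$. Then $F(A)\eqI u$. For
$a\subset A$ and $v\subset\Nat$, we have $v\eqI F(a)$ if and only if there
is $b\subset u$ such that $b\eqI v$ and $\Psi(b)=_{\cJ}a$. This relation is
analytic. By Lemma \ref{graph} there is a continuous
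$\Theta:\mathcal P(A)\to\PN$ that agrees with $F$ modulo $\cI$. Now
\[
F(z)\cap u\eqI F(z\cap A)\eqI\Theta(z\cap A)
\]
for all $z\subset\Nat$, and so $u\in\cK(\Phi)$.
\end{proof}

\section{More consequences of PFA}

Under CH there are many isomorphisms between analytic quotients. For
example, the quotients over all proper $F_\sigma$ ideals are isomorphic
\cite{JuKr}. Under PFA the only isomorphisms are those that no forcing can
destroy.

\begin{corollary}[PFA]
Let $\cI$ and $\cJ$ be analytic ideals. There are at most $\mathfrak c$
isomorphisms between $\PN/\cJ$ and $\PN/\cI$, and each of them extends to
an isomorphism between the corresponding quotients in every forcing
extension. If the ideals are Borel and the quotients are isomorphic, then
they are isomorphic in every inner model containing Borel codes for the
ideals.
\end{corollary}

\begin{proof}
By Theorem \ref{mainthm}, an isomorphism and its inverse have continuous
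liftings, and there are only $\mathfrak c$ continuous functions. The
statement that two continuous functions induce mutually inverse
isomorphisms is $\Pi^1_2$, and it is $\Pi^1_1$ when the ideals are Borel.
Now apply Shoenfield's theorem.
\end{proof}

An ideal $\cI$ has the \emph{Radon--Nikodym property} if every
topologically trivial homomorphism from $\PN/\fin$ into $\PN/\cI$ is
trivial. It is a theorem of ZFC that the non-pathological analytic
$P$-ideals have this property \cite{Farah00}, and many further Borel
examples were found by Kanovei and Reeken \cite{KaRe}. Theorem
\ref{mainthm} immediately gives the following.

\begin{corollary}[PFA]
If $\cI$ and $\cJ$ are analytic ideals and $\cI$ has the Radon--Nikodym
property, then every isomorphism from $\PN/\cJ$ onto $\PN/\cI$ is trivial.
\end{corollary}

For embeddings we have a local conclusion.

\begin{corollary}[PFA]
Let $\cI$ and $\cJ$ be analytic ideals and let $\Phi$ embed $\PN/\cJ$ into
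$\PN/\cI$. Then every set not in $\cJ$ has a subset in
$\cont(\Phi)\setminus\cJ$.
\end{corollary}

\begin{proof}
If $B\notin\cJ$, then the ideal $\{A:A\cap B\in\cJ\}$ is meager by Lemma
\ref{meager}(2). By Theorem \ref{localthm} it does not contain
$\cont(\Phi)$.
\end{proof}

Two strengthenings are not settled here. The first is the form of Farah's
conjecture for arbitrary homomorphisms $\Phi$ into analytic quotients. In
Theorem \ref{localthm} the continuous function depends on the member of
$\cont(\Phi)$. We do not know whether a single function always serves on a
non-meager ideal, or whether $\cont(\Phi)$ must be ccc over fin. The second
is whether PFA can be replaced by OCA and MA in Theorem \ref{mainthm}.

\end{document}
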